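\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\KC}{\mathsf{K}}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Lipschitz actions of $SL(n,\Z)$ on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An action of a lattice in $SL(n,\R)$, $n\geq 3$, by bi-Lipschitz homeomorphisms on a compact manifold of dimension less than $n-1$ has finite image. This includes all finite-index subgroups of $SL(n,\Z)$, and the bound on the dimension is sharp. The last step of the proof uses the recently announced solution of the Hilbert--Smith conjecture.
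\end{abstract}

\section{Introduction}

This paper concerns actions of $SL(n,\Z)$, and of the other lattices in $SL(n,\R)$, by homeomorphisms that need not be differentiable. Each of these groups acts with infinite image on the sphere of rays in $\R^n$. We show that no Lipschitz action does so in a smaller dimension.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in $SL(n,\R)$, $n\geq 3$, and let $M$ be a compact Lipschitz manifold with $\dim M<n-1$. Then every action of $\Gamma$ on $M$ by bi-Lipschitz homeomorphisms has finite image.
\end{theorem}

We assume no invariant volume, no torsion in $\Gamma$, and no common bound on the Lipschitz constants. The theorem is the Lipschitz version of the following case of Zimmer's conjecture, formulated by Farb and Shalen (see \cite{FS}).
\smallskip

\noindent\textbf{Conjecture.} \textit{For $n\geq 3$, a finite-index subgroup of $SL(n,\Z)$ has no smooth action with infinite image on a compact manifold of dimension less than $n-1$.}
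\smallskip

For continuous actions of the full group $SL(n,\Z)$ on mod $2$ homology spheres, see Parwani \cite{Par} and Bridson and Vogtmann \cite{BV}. Ye \cite{Ye} treats manifolds with suitable Euler characteristic. These arguments use elements of finite order, so they do not pass to finite-index subgroups. For arbitrary manifolds the best earlier result is the following (see \cite{BFH1,BFH2,BFH3,BDZ}, and \cite{LM} for recent work on smooth volume-preserving actions).

\begin{theorem}[Brown--Fisher--Hurtado; Brown--Damjanovi\'c--Zhang]
The conclusion of Theorem \ref{main} holds for actions by $C^1$ diffeomorphisms.
\end{theorem}

Its proof rests on the Lyapunov exponents of measures that may be singular. A Lipschitz map can fail to be differentiable at almost every point for such a measure. The gap between the two regularity classes is already wide in dimension one. Every countable group of circle homeomorphisms is conjugate to a group of bi-Lipschitz ones \cite{DKN}, so Theorem \ref{main} contains the next result (see \cite{Wit,DH}).

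\begin{theorem}[Witte; Deroin--Hurtado]\label{circle}
Continuous actions on the circle of lattices in $SL(n,\R)$, $n\geq 3$, have finite image.
\end{theorem}

Most of our work goes into the following statement.

\begin{theorem}\label{factor}
In the situation of Theorem \ref{main}, let $M$ be closed and connected. There is an equivariant continuous surjection $\pi:M\to M_0$ onto a finite-dimensional compact metric space on which $\Gamma$ acts by isometries, such that each fiber of $\pi$ has a basis of neighborhoods that are open cells.
\end{theorem}

We deduce Theorem \ref{main} from this and the Hilbert--Smith conjecture, for which we cite the preprint \cite{OAI}. Neither Theorem \ref{factor} nor the case $\dim M\leq 2$ of Theorem \ref{main} depends on that preprint.

In section 2, the Borsuk--Ulam theorem gives a substitute for the fact that a smooth action has at most $\dim M$ Lyapunov exponents. In section 3, we derive from it an invariance principle. Its smooth models are those of Ledrappier \cite{Led} and Avila and Viana \cite{AV}; see \cite{BRW,BDZ} for their role in lattice actions. In section 4, we show that small balls are hardly distorted along most orbits. In section 5, we prove that averages over $\Gamma$ converge. The main theorems are proved in section 6, and section 7 treats dimensions one and two.

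\subsection*{Definitions and Notation}

A \textit{Lipschitz manifold} is a metric space $(M,d)$ that is locally bi-Lipschitz homeomorphic to open subsets of a Euclidean half-space. Doubling $M$ and passing to a finite-index subgroup, we assume that $M$ is closed and connected, of diameter at most $1$ and dimension $m\geq 1$. Put $r=n-1$, so that $m<r$. A $2^{-k}$-separated subset of a ball of radius $2^{-j}$ has at most $C2^{m\max(k-j,0)}$ points, and a small ball is contractible in the concentric ball of $C$ times the radius. Here and below $C$ and $c$ are positive constants that may change from line to line. Logarithms are to base $2$.

Let $G=SL(n,\R)$, and let $|g|$ be the distance from $g$ to the identity in a right-invariant Riemannian metric. Let $\fa=\{p\in\R^n:\sum p_i=0\}$, $\fa_\Z=\fa\cap\Z^n$ and $a_p=\mathrm{diag}(2^{p_1},\dots,2^{p_n})$. Write $[p]\in\fa_\Z$ for the integer part of $p$ in a fixed basis of $\fa_\Z$. For a root $\alpha(p)=p_i-p_j$, let $u_\alpha(s)$ be the elementary matrix with $(i,j)$ entry $s$. Then $a_pu_\alpha(s)a_{-p}=u_\alpha(2^{\alpha(p)}s)$. The root is positive if $i<j$, and $p$ is \textit{dominant} if $p_1\geq\dots\geq p_n$. We use these standard facts.

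\begin{itemize}
\item[(F1)] The word length of $\gamma\in\Gamma$ is at most $C|\gamma|$ \cite{LMR}.
\item[(F2)] The points of $G/\Gamma$ with no representative satisfying $|g|\leq R$ have Haar measure at most $C2^{-cR}$ \cite{KM}.
\item[(F3)] The group $G$ and its dense subgroup $\Lambda=SL(n,\Z[1/2])$ have property (T) \cite{BHV}. The group $\Lambda$ is perfect and is generated by its elementary matrices.
\item[(F4)] There are $c,C,l$ such that $|\langle g\xi,\xi\rangle|\leq C2^{-c|g|}\|\xi\|_{(l)}^2$ for every smooth vector $\xi$ in a unitary representation of $G$ without invariant vectors. Here $\|\cdot\|_{(l)}$ is the Sobolev norm of order $l$ \cite{Cow,KS}.
\end{itemize}

Fix a finite symmetric generating set $S$ of $\Lambda$. Every element of a bounded subset of $G$ is within $2^{-j}$ of an element of $\Lambda$ of word length $O(j)$. To see this, factor it into elementary matrices and expand their entries in base $2$.

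The \textit{suspension} is $\Omega=(G\times M)/\Gamma$, where $[g\gamma,z]=[g,\gamma z]$. It is a bundle over $G/\Gamma$, and $G$ acts on it from the left. The distance between $[g,z]$ and $[g,z']$ is defined as
\[
d_g(z,z')=\sup_{\gamma\in\Gamma}2^{-C_0|g\gamma^{-1}|}d(\gamma z,\gamma z').
\]
This gives a metric on each fiber, which we also call $d$. By (F1), for large $C_0$,
\begin{equation}\label{metric}
2^{-C_0|g|}d\leq d_g\leq 2^{C_0|g|}d\ \text{ on } M,\qquad d(gx,gy)\leq 2^{C_0|g|}d(x,y)\ \text{ on }\Omega.
\end{equation}
Put $h(x,y)=-\log d(x,y)\geq 0$. The \textit{drift} of $g$ at $x$ down to depth $t$ is
\[
\dr^t(g,x)=\sup_y\big|\min(t,h(gx,gy))-\min(t,h(x,y))\big|,
\]
with $y$ in the fiber of $x$. It is nondecreasing in $t$, it is at most $C_0|g|$, and
\begin{gather}
\dr^t(g'g,x)\leq\dr^t(g,x)+\dr^t(g',gx),\qquad \dr^t(g^{-1},gx)=\dr^t(g,x),\label{sub}\\
\dr^t(g,x')\leq 2\dr^t(g,x)+2\quad\text{if } d(x,x')\leq 2^{-t}.\label{near}
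\end{gather}
The last inequality comes from the triangle inequality for $\max(d,2^{-t})$.

For a signed measure $\sigma$ on $\Omega$, let $\|\sigma\|_t$ be the supremum of $\int F\,d\sigma$ over Borel functions with $|F|\leq 1$ that are $2^t$-Lipschitz on each fiber. Then $\|g\sigma\|_{t-C_0|g|}\leq\|\sigma\|_t$. If $\mu,\mu'$ are positive and $E^+$ contains the fiberwise $2^{-t}$-neighborhood of $E$, then
\begin{equation}\label{nbhd}
\mu'(E)\leq\mu(E^+)+\|\mu-\mu'\|_t.
\end{equation}
The \textit{defect} of $\nu$ is $\df_t(\nu)=\max_{s\in S}\|s\nu-\nu\|_t$. Finally, $\varphi$ is a fixed smooth probability density on $G$ supported in $\{|g|\leq 1\}$.

The letter $T$ denotes an integer tending to infinity, and we often omit it as an index. In sections 2 and 3, limits, $o(\cdot)$ and ``for large $T$'' refer to a nonprincipal ultrafilter. To apply the results to a subsequence, choose an ultrafilter containing it.

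\section{Information and dimension}

Fix a countable dense $\Gamma$-invariant set $M'\subset M$. For each integer $k$ fix a maximal $2^{-k}$-separated set $N_k\subset M'$, and let $[x]_k$ be a point of $N_k$ nearest to $x$. Enumerate $M'$ and $\Gamma$. Fix an oracle for the group law, the action on $M'$, the sets $N_k$, the maps $[\cdot]_k$ and the relations $d(x,x')<2^{-k}$. Let $\KC(a\mid b)$ be Kolmogorov complexity relative to this oracle, that is, the length of the shortest program that outputs $a$ on input $b$.

We use it only as a device for counting, through two properties (see \cite{SUV}). If a program of length $l$ enumerates, on input $b$, a set of at most $N$ objects containing $a$, then $\KC(a\mid b)\leq\log N+O(l+1)$. The second property is the chain rule
\[
\KC(a,a'\mid b)=\KC(a\mid b)+\KC(a'\mid a,b)+O(\log(2+\KC(a,a'\mid b))).
\]

Let $\mathcal B\subset\R^r$ be a cube, cut into congruent closed cubes called \textit{cells}. Let $I\subset(0,\infty)$ be a compact interval of positive length. Suppose that for each $T$ we have a point $y\in M'$ and an $o(1)$-dense set $P_T\subset\mathcal B$ of at most $T$ points. Suppose also that each $p\in P_T$ carries an element $\gamma(p)\in\Gamma$ and an integer $0\leq k(p)\leq O(T)$, and that uniformly in $p,q$,
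\begin{equation}\label{lip}
|\gamma(p)\gamma(q)^{-1}|+|k(p)-k(q)|\leq CT|p-q|+o(T).
\end{equation}
Extend $\gamma$ and $k$ to $\mathcal B$ by using a nearest point of $P_T$. For $z=(p,t)\in\mathcal B\times I$ put
\[
k(z)=k(p)+\lfloor tT\rfloor,\qquad W(z)=[\gamma(p)y]_{k(z)}.
\]
Thus $W(z)$ is the position of $y$, seen from $p$, to a precision set by $t$. For a cell $Q$, let $B_Q$ be the list of all $k(p)$ and $\gamma(p)\gamma(q)^{-1}$ with $p,q\in P_T$ in the concentric cube of twice the size. A \textit{chain} is a sequence $z_0,\dots,z_N$ together with cells $Q_j$ such that $z_{j-1},z_j\in Q_j\times I$. Its \textit{cost} is $\sum_j\KC(W(z_j)\mid W(z_{j-1}),B_{Q_j})$.

\begin{theorem}\label{cross}
There is a coordinate of $\R^r$ with the following property. For every $\eta>0$, some chain, independent of $T$, runs from the lower to the upper face of $\mathcal B$ in this coordinate and has cost at most $\eta T$ for large $T$.
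\end{theorem}

For the rest of this section we assume that the theorem fails. We first zoom in at a point of differentiability, much as in \cite{CK}.

\begin{lemma}\label{zoom}
There are a cell $Q$, an interior point $z_*$ of $Q\times I$ and numbers $\delta_T\to 0$ with the following properties. Put $\tau=\delta_TT$, and rename the point $z_*+\delta_Tz$ as $z\in\R^r\times\R$. Then $\log T=o(\tau)$, $k(p,t)=k(p,0)+t\tau+O(1)$, $k(p,0)/\tau\to\infty$, and \eqref{lip} holds with $\tau$ in place of $T$. Moreover, $\kappa(a\mid b)=\lim\KC(a\mid b,B_Q)/\tau$ satisfies
\begin{gather}
\kappa(W(p,0)\mid W(q,0))+\kappa(W(q,0)\mid W(p,0))\geq c|p-q|,\label{lower}\\
\kappa(W(z)\mid W(z_1),W(z_2))=0\quad\text{for } z\in[z_1,z_2].\label{convex}
\end{gather}
\end{lemma}

\begin{proof}
Counting net points in a ball gives $\KC(W(z')\mid W(z),B_Q)\leq CT|z-z'|+o(T)$ on $Q\times I$. Hence these complexities, divided by $T$, converge uniformly. Adding the limits for the two orders of $z,z'$ gives a Lipschitz pseudometric $\rho_Q$ on $Q\times I$. Glue these pseudometrics along chains, and let $\phi_i(z)$ be the resulting distance from $z$ to the set lying over the $i$th lower face. The map $\phi=(\phi_1,\dots,\phi_r)$ is Lipschitz.

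By assumption $\phi_i\geq c>0$ over the $i$th upper face, for every $i$. By the Poincar\'e--Miranda theorem, $\phi(\mathcal B\times\{t\})\supset[0,c]^r$ for every $t$. So $\partial\phi/\partial p$ is invertible on a set of positive measure. Kirchheim's theorem \cite{Kir} says that for almost every $z_*\in Q\times I$ there is a seminorm $\mathcal N$ with
\[
\rho_Q(z,z')=\mathcal N(z-z')+o(|z-z_*|+|z'-z_*|).
\]
Choose an interior point $z_*$ with both properties. Since $|\phi_i(z)-\phi_i(z')|\leq\rho_Q(z,z')$, we have $\mathcal N(v,0)\geq c|v|$. Let $\delta_T\to0$ so slowly that $\log T$ and all the uniform $o(T)$ errors above are $o(\tau)$. Then
\[
\kappa(W(z)\mid W(z'))+\kappa(W(z')\mid W(z))=\mathcal N(z-z'),
\]
and only \eqref{convex} remains to be checked.

Write $W,W_1,W_2$ for the three points. The seminorm $\mathcal N$ is additive along the segment, and each of the two terms on the left satisfies the triangle inequality. So each is additive, and
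\[
\kappa(W,W_2\mid W_1)\leq\kappa(W\mid W_1)+\kappa(W_2\mid W)=\kappa(W_2\mid W_1).
\]
The chain rule now gives \eqref{convex}.
\end{proof}

We keep the new coordinates. A \textit{point} now means a sequence $x=(x_T)$ in $M'$. Put $W_x(p,t)=[\gamma(p)x]_{k(p,t)}$, and call $x$ \textit{convex} if $W_x$ satisfies \eqref{convex}. Define
\[
H_p(x,x')=\lim\frac{-\log d(\gamma(p)x,\gamma(p)x')-k(p,0)}{\tau}\in[-\infty,\infty].
\]
This changes by at most $C|p-q|$ when $p$ is replaced by $q$. It satisfies the ultrametric inequality $H_p(x,x'')\geq\min(H_p(x,x'),H_p(x',x''))$. Counting net points gives
\begin{equation}\label{count}
\kappa(W_{x'}(q,t')\mid W_x(p,t))\leq m\max\{0,\ t'-\min(t,H_p(x,x'))+C|p-q|\}.
\end{equation}

The next lemma copies a tuple of points while keeping only prescribed information about it. It is a variant of P. M. Neumann's separation lemma for permutation groups.

\begin{lemma}\label{copy}
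Let $x_1,\dots,x_l$ be convex points, let $\mathcal C$ be a sequence of finite objects, and put $\psi_i(p)=\sup\{t:\kappa(W_{x_i}(p,t)\mid\mathcal C)=0\}$. There are convex points $x'_1,\dots,x'_l$ such that for all $p,i,j$,
\[
H_p(x'_i,x'_j)=H_p(x_i,x_j),\quad H_p(x'_i,x_i)=\psi_i(p),\quad H_p(x'_i,x_j)\leq H_p(x_i,x_j).
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$ and a finite set $Z$ of rational points $z=(p,t)$. Call $(i,z)$ \textit{known} if $\kappa(W_{x_i}(z)\mid\mathcal C)=0$ and \textit{unknown} otherwise. For each $T$ consider the tuples $X'\in(M')^l$ such that
\begin{enumerate}
\item $W_{x'_i}(z)=W_{x_i}(z)$ for all known $(i,z)$;
\item for $z\in Z$, the inequality $d(\gamma(p)x'_i,\gamma(p)x'_j)<2^{-k(z)}$ holds exactly when it holds for $x_i,x_j$;
\item $\KC(W_{x'_i}(z)\mid W_{x'_i}(z_1),W_{x'_i}(z_2),B_Q)\leq\eta\tau$ if $z,z_1,z_2\in Z$ and $z\in[z_1,z_2]$.
\end{enumerate}
For large $T$ the original tuple $X$ is one of them. A program of length $o(\tau)$ enumerates them from $(\mathcal C,B_Q)$. We claim that one of them also satisfies
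\begin{enumerate}
\item[4.] $d(\gamma(p)x'_i,\gamma(p)x_j)\geq 2^{-k(z)-1}$ for all unknown $(i,z)$ and all $j$.
\end{enumerate}

We may assume that some pair is unknown. Say that $X''$ \textit{avoids} $X'$ if $d(\gamma(p)x''_i,\gamma(p)x'_j)\geq 2^{-k(z)}$ for all unknown $(i,z)$ and all $j$. Run the enumeration and keep each tuple that avoids all the tuples kept before it. Suppose that at most $l^2|Z|$ are kept. Then $X$ fails to avoid one of them, possibly itself. So for some unknown $(i,z)$, the point $W_{x_i}(z)$ lies in a set of bounded size enumerated by a program of length $o(\tau)$. This is absurd, so more than $l^2|Z|$ tuples are kept. Two of them cannot violate condition 4 for the same $(i,z,j)$, since the later one avoids the earlier. This proves the claim.

Now let $Z$ exhaust the rational points and let $\eta\to0$, both slowly enough in $T$. By \eqref{count}, the limiting statements extend by continuity from rational points to all points. We get convex points $x'_i$ with the first required property and with
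\[
H_p(x'_i,x_j)\leq\psi_i(p)\leq H_p(x'_i,x_i)\quad\text{for all } j.
\]
Taking $j=i$ gives the second property. The ultrametric inequality then gives the third.
\end{proof}

Let $\Delta^{k-1}$ be the simplex of probability vectors in $\R^k$, with $\Delta^{-1}$ empty.

\begin{definition}
A \textit{$k$-cube of ratio $A$} consists of convex points $x_\epsilon$, $\epsilon\in\{\pm1\}^k$, one of which is $y$; a number $\delta>0$; a flat round disc $\Sigma\subset\R^r$ of dimension $r-k$ and radius $A\delta$; and a continuous map $z:\Sigma\times\Delta^{k-1}\to\R^r\times\R$ with $|z(\sigma,w)-(\sigma,0)|\leq\delta$. We require:
\begin{itemize}
\item[(a)] $H_\sigma(x_\epsilon,x_{\epsilon'})\geq-\delta$ for all $\sigma\in\Sigma$ and all $\epsilon,\epsilon'$;
\item[(b)] if $z(\sigma,w)=(p,t)$, then $H_p(x_\epsilon,x_{\epsilon'})>t$ when $\epsilon'=\epsilon$ on the support of $w$, and $H_p(x_\epsilon,x_{\epsilon'})<t$ when $\epsilon'=-\epsilon$ on the support of $w$.
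\end{itemize}
\end{definition}

\begin{lemma}\label{cubes}
For every $k\leq r$ there are $k$-cubes of arbitrarily large ratio.
\end{lemma}

\begin{proof}
For $k=0$ take the point $y$. Let $k<r$, take a $k$-cube of large ratio $A$, and put $R=A\delta$. No constant below depends on this cube.

By \eqref{lower} there are $p_1,p_2\in\Sigma$, within $R/4$ of the center and at distance $R/4$ from each other, with $\kappa(W_y(p_2,0)\mid W_y(p_1,0))\geq cR$. Let $b$ be a small constant multiple of $R$, and let $\mathcal C=(W_{x_\epsilon}(p_1,b))_\epsilon$. By (a) and \eqref{count},
\[
\kappa(\mathcal C\mid W_y(p_1,0))\leq 2^km(b+\delta)<cR.
\]
So $\kappa(W_y(p_2,0)\mid\mathcal C)>0$. Apply Lemma \ref{copy} and put $\psi=\min_\epsilon\psi_\epsilon$. Then $\psi(p_1)\geq b$ and $\psi(p_2)\leq0$. The function $\psi$ is $C$-Lipschitz by \eqref{count}. It is concave because the points $x_\epsilon$ are convex.

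In the affine span of $\Sigma$, let $p_*$ be a zero of $\psi$ nearest to $p_1$. Write $p_*-p_1=R_*\mathbf n$ with $|\mathbf n|=1$; then $b/C\leq R_*\leq R/4$. On the ball of radius $R_*$ about $p_1$ in this span, concavity gives $\psi(p)\geq b(1-|p-p_1|/R_*)$. Hence a supergradient at $p_*$ of the restriction of $\psi$ has the form $-s\mathbf n$ with $s\geq b/R_*$.

Let $\Sigma'\subset\Sigma$ be the disc of radius $\sqrt{\delta R}$ centered at $p_*$ and orthogonal to $\mathbf n$. For $\sigma\in\Sigma'$ put $\sigma^\pm=\sigma\pm C_2\delta\mathbf n$. Then $|\sigma^--p_1|\leq R_*-(C_2-C)\delta$, and therefore
\[
\psi(\sigma^-)\geq c(C_2-C)\delta,\qquad\psi(\sigma^+)\leq-cC_2\delta.
\]
By (a) there is $C_1>1$ such that $H_p(x_\epsilon,x_{\epsilon'})>-C_1\delta$ for $p$ within $\delta$ of $\Sigma$. Choose $C_2$ so large that $\psi>\delta$ within $\delta$ of $\sigma^-$, and $\psi<-C_1\delta$ within $\delta$ of $\sigma^+$. The ultrametric inequality then gives, for all $\epsilon,\epsilon'$,
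\begin{equation}\label{far}
H_p(x_\epsilon,x'_{\epsilon'})<-C_1\delta\quad\text{if } |p-\sigma^+|\leq\delta.
\end{equation}

The new cube has points $x_{(\epsilon,1)}=x_\epsilon$ and $x_{(\epsilon,-1)}=x'_\epsilon$, and disc $\Sigma'$. Write a point of $\Delta^k$ as $((1-s)w,s)$. As $s$ goes from $0$ to $1$, the new map moves in three stages. First it follows $z(\cdot,w)$ along the segment from $\sigma^-$ to $\sigma^+$. Next the coordinate $t$ decreases linearly to $-C_1\delta$. Last, the coordinate $p$ moves linearly to $\sigma^+$. For $k=0$ the map is just $(\sigma^+,-C_1\delta)$.

We check (b). At $s=0$ we have $H_p(x_\epsilon,x'_\epsilon)>t$ for all $\epsilon$, so (b) follows from the old cube. Let $s>0$. Two points whose indices agree on the support are both primed or both unprimed. They satisfy $H_p>t$ by the old (b) in the first two stages, and by the choice of $C_1$ in the third. Of two points whose indices are opposite on the support, exactly one is primed. They satisfy $H_p<t$ by the old (b) and the last inequality of Lemma \ref{copy} in the first stage, and by \eqref{far} afterwards.

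Since $\psi\geq-C\delta$ on $\Sigma'$, the remaining conditions hold with $C\delta$ in place of $\delta$. The new ratio is $\sqrt A/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}]
Since $m+1\leq r$, there is an $(m+1)$-cube. Fix $\sigma\in\Sigma$. For $\theta\in S^m$ put $z(\theta)=(p(\theta),t(\theta))=z(\sigma,(\theta_i^2)_i)$. Let $\mathcal E(\theta)$ be the set of $\epsilon$ with $\epsilon_i\theta_i\geq0$ for all $i$. By (b) and compactness there is $\eta>0$ such that, for $\epsilon\in\mathcal E(\theta)$, the number $H_{p(\theta)}(x_\epsilon,x_{\epsilon'})$ exceeds $t(\theta)+\eta$ if $\epsilon'\in\mathcal E(\theta)$, and is less than $t(\theta)-\eta$ if $\epsilon'\in\mathcal E(-\theta)$.

Triangulate $S^m$ so that each simplex lies in a closed orthant and $z$ varies on it by at most $\eta'$, where $\eta'$ is much smaller than $\eta$. For large $T$ we build a continuous map $f:S^m\to M$ such that
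\[
d\big(\gamma(p(\theta))f(\theta'),\gamma(p(\theta))x_\epsilon\big)\leq2^{-k(z(\theta))-(\eta-L_j\eta')\tau}
\]
whenever $\theta,\theta'$ lie in a common $j$-simplex and $\epsilon\in\mathcal E(\theta)$. The constants $L_j$ do not depend on $\eta'$. Send a vertex $\theta$ to any $x_\epsilon$ with $\epsilon\in\mathcal E(\theta)$. Given a simplex in the orthant $\epsilon$, pick a point $\theta$ in it. By induction and \eqref{lip}, $\gamma(p(\theta))f$ maps its boundary into a ball about $\gamma(p(\theta))x_\epsilon$ whose radius has the required form. Extend the map within a ball $C$ times as large. By \eqref{lip} and the choice of $\eta$, the estimate follows for the other $\theta$ and $\epsilon$.

Since $z(-\theta)=z(\theta)$, the estimate gives $f(\theta)\neq f(-\theta)$ for every $\theta$. Since $k(p,0)/\tau\to\infty$, the image of $\gamma(0)f$ lies in a single chart. This contradicts the Borsuk--Ulam theorem.
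\end{proof}

\section{An invariance principle}

We want to study the position of a point both absolutely and relative to a second point. To treat these together, add to each fiber of $\Omega$ a point $*$ at distance $1$ from all the others. This gives a $G$-space $\Omega^*$.

\begin{definition}
A \textit{test sequence} is a sequence $f=(f_T)$ of Borel functions of pairs $\omega=(x,y)$ in a common fiber of $\Omega^*$, with $|f|\leq C_f$ and $|f(g\omega)-f(\omega)|\leq C_f|g|$, such that for $x\neq y$,
\[
|f(x,y)-f(x',y')|\leq2^{o(T)}\,\frac{d(x,x')+d(y,y')}{d(x,y)}.
\]
Given pairs $\omega_T$, let $\bar f$ be the weak* limit of the functions $p\mapsto f_T(a_{[Tp]}\omega_T)$ in $L^\infty$ of the unit ball of $\fa$.
\end{definition}

If $f$ is a test sequence and $\lambda\in\Lambda$, then so is $f\circ\lambda$.

\begin{theorem}\label{IP}
There is a constant $R_0$ with the following property. Let $0\leq t_T\leq O(T)$. Let $\mu_T$ be probability measures on $\Omega^*$ whose projections to $G/\Gamma$ are within $2^{-cT}$ of Haar measure in total variation, and suppose that
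\[
\|g\mu_T-\mu_T\|_{t_T+R_0T}\leq2^{-cT}\quad\text{for } |g|\leq R_0T,
\]
for some $c>0$. Let $\mu_T(E_T)\geq2^{-o(T)}$, and let $\mathcal F$ be a countable family of test sequences. Then there are $x_T\in E_T$ such that, for all $y_T\in\Omega$ with $h(x_T,y_T)\leq t_T$, the pairs $(x_T,y_T)$ give $\overline{f\circ\lambda}=\bar f$ for all $f\in\mathcal F$ and $\lambda\in\Lambda$.
\end{theorem}

The idea is that a failure of invariance lets the position of $y$ predict random digits of the base point. Along a chain of small cost it would predict more digits than it has information for.

Choose $\varepsilon_T\to0$ with $\varepsilon_T\geq T^{-1/4}$ and $\mu_T(E_T)\geq2^{-\varepsilon_T^2T}$. Call $x$ \textit{shallow} if, for all $q\in\fa_\Z$ with $|q|\leq2T$, the projection of $a_qx$ has a representative with $|g|\leq\varepsilon_TT$. By (F2), the other points have measure $o(\mu_T(E_T))$.

Fix the following data: a basis of $\fa^*$ consisting of roots, used as coordinates; a member $\alpha$ of this basis; $u=u_\alpha(\sigma)\in\Lambda$; a test sequence $f$; a rational $\eta>0$; an even integer $J$; and a rational cube $\mathcal B$ of side $\ell$ in the unit ball, cut into $J^r$ cells. Put
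\[
\Delta_uf=2f-f\circ u-f\circ u^{-1},\qquad I=[A\ell/J,2A\ell/J],
\]
where $A$ is a large constant depending only on the action. Let $P_T\subset\mathcal B$ be $o(1)$-dense with at most $\varepsilon_T^{-1/2}$ points.

Let $x=[g,x_0]$ be shallow, and let $y=[g,y_0]$ with $y_0\in M'$ and $h(x,y)\leq t_T+1$. Write $\omega=(x,y)$. For $p\in P_T$ let $\gamma(p)$ be such that $a_{[Tp]}g\gamma(p)^{-1}$ lies in a fixed Borel Dirichlet domain for $\Gamma$, and put $k(p)=\lfloor h(a_{[Tp]}\omega)\rfloor$. Then \eqref{lip} holds, so the costs of chains for $y_0$ are defined. Call $x$ \textit{exceptional} if for some such $y$,
\begin{itemize}
\item[(i)] for every cell $Q$, the average of $\Delta_uf(a_q\omega)$ over $q\in\fa_\Z\cap TQ$ is at least $2\eta$;
\item[(ii)] some chain with at most $\sqrt T$ steps and cost at most $\ell T/J$ runs from the lower to the upper $\alpha$-face.
\end{itemize}

\begin{lemma}\label{predict}
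There is $J_0$, depending on $f,u,\eta$ but not on $\mathcal B$, such that for $J\geq J_0$ the exceptional points have exponentially small $\mu_T$-measure.
\end{lemma}

\begin{proof}
STEP 1: Sampling points. Let $L$ be a large multiple of $n$, depending on $f,u,\eta$. Let $v\in\fa_\Z$ have $\alpha(v)=L$ and all other coordinates zero. Number the layers of cells $1,\dots,J$ in order of increasing $\alpha$. Let $x$ be exceptional, with $y$ and a chain as above. For even $i$, let $z^{(i)}$ be the first point of the chain over the closed layer $i-1$. The cells used to reach it lie in layers at most $i-2$.

Pick a cell $Q$ of layer $i$ within $C\ell/J$ of the projection of $z^{(i)}$. By (i), $\fa_\Z\cap TQ$ contains a progression with step $v$ and $\lfloor\ell T/(JL)\rfloor-1$ terms, on which $\Delta_uf(a_q\omega)$ has average at least $\eta$. Joining these progressions gives $q_1,\dots,q_N$ with
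\[
N\geq\frac{\ell T}{3L},\qquad\alpha(q_{j+1})\geq\alpha(q_j)+L,\qquad\sum_j\Delta_uf(a_{q_j}\omega)\geq\eta N.
\]
The number of possible sequences $(q_j)$ is polynomial in $T$. So we fix one, and bound the measure of the set $\mathcal X$ of exceptional points that give rise to it.
\smallskip

STEP 2: Random digits. For $e\in\{0,1\}^N$ put
\[
s_j=\sigma\sum_{l\leq j}e_l2^{-\alpha(q_l)},\qquad g_j=a_{q_j}u_\alpha(s_{j-1}),\qquad\omega^e=(x^e,y^e)=u_\alpha(-s_N)\omega.
\]
For large $T$ these group elements have norm at most $CT$, with $C$ independent of the data. For any pair $\omega'$ put
\[
X_j(\omega')=(-1)^{e_j}\big(f(g_j\omega')-f(ug_j\omega')\big).
\]
We have $g_j\omega^e=u_\alpha(-\sigma e_j+O(2^{-L}))a_{q_j}\omega$. So the mean of $X_j(\omega^e)$ over $e$ is $\frac12\Delta_uf(a_{q_j}\omega)+O(2^{-L})$. We fix $L$ so that the error is below $\eta/8$. Since $|X_j|\leq2C_f$,
\begin{equation}\label{win}
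\sum_jX_j(\omega^e)\geq\eta N/4
\end{equation}
for a proportion at least $\eta/(16C_f)$ of the strings $e$.
\smallskip

STEP 3: Few strategies. A \textit{strategy} at $\hat x\in\Omega^*$ assigns to each $(e_1,\dots,e_{j-1})$ a point $\hat y_j$ in the fiber of $\hat x$. At each $\hat x$ we construct at most $2^{C\ell T/J}$ strategies, with $C$ independent of the data, having this property: if $x\in\mathcal X$, $e\in\{0,1\}^N$ and $d(\hat x,x^e)\leq2^{-t_T-R_0T}$, then for one of them $X_j(\hat x,\hat y_j)=X_j(\omega^e)+o(1)$ uniformly in $j$.

Write $\hat x=[\hat g,\hat x_0]$ with $\hat g$ in the Dirichlet domain. For such $x$ and $e$ we use the representative $g=u_\alpha(s_N)\hat g$. A strategy is named by the following advice.
\begin{itemize}
\item For each $p\in P_T$, the integer $k(p)$ and the position of $\gamma(p)$ in the list of all $\gamma$ with $|a_{[Tp]}u_\alpha(s_{j(p)})\hat g\gamma^{-1}|\leq2\varepsilon_TT$. Here $j(p)$ is the number of $j$ with $\alpha(q_j)<\alpha([Tp])$. The list contains $\gamma(p)$, because $2^{\alpha([Tp])}(s_N-s_{j(p)})$ is bounded, and it has $2^{O(\varepsilon_TT)}$ members. This takes $o(T)$ bits in all.
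\item The cells of the chain, the points of $P_T$ and the integers $\lfloor tT\rfloor$ that it uses, and the indices of the $z^{(i)}$. This takes $o(T)$ bits.
\item The net point $W(z_0)$, where $z_0=(p,t)$. It lies within $2^{-k(p)+o(T)}$ of $\gamma(p)\hat x_0$, so its position among such net points takes $2mA\ell T/J+o(T)$ bits. If $\hat x_0=*$, then $k(p)=0$ and we use the whole net.
\item The programs that compute each $W(z_l)$ from $W(z_{l-1})$ and $B_{Q_l}$. By (ii) this takes $\ell T/J+o(T)$ bits.
\end{itemize}
If $q_j/T$ is in layer $i$, the strategy decodes the chain as far as $z^{(i)}=(p,t)$ and returns $\hat y_j=[\hat g,\gamma(p)^{-1}W(z^{(i)})]$. This uses only points $p'\in P_T$ with $\alpha([Tp'])<\alpha(q_j)$, and hence only $e_1,\dots,e_{j-1}$. If the advice cannot be decoded in this way, the strategy returns $\hat x$.

Suppose that the advice is correct. Since $|q_j-Tp|\leq C\ell T/J$, \eqref{metric} gives
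\begin{gather*}
h(g_jx^e,g_jy^e)\leq k(p)+C\ell T/J\leq t_T+CT,\\
h(g_j\hat y_j,g_jy^e)\geq k(p)+(A-C)\ell T/J,\qquad h(g_j\hat x,g_jx^e)\geq t_T+(R_0-C)T.
\end{gather*}
For large $A$ and $R_0$, both errors are exponentially small compared with $d(g_jx^e,g_jy^e)$. The required property follows from the definition of a test sequence.
\smallskip

STEP 4: Counting. Let $Z_e$ be the set of $\hat x$ at which one of these strategies has $\sum_jX_j(\hat x,\hat y_j)\geq\eta N/8$. For fixed $\hat x$ and a fixed strategy, the terms are martingale differences in $e$. By Azuma's inequality, the proportion of $e$ with $\hat x\in Z_e$ is at most
\[
2^{C\ell T/J}\exp\big(-\eta^2N/(512C_f^2)\big).
\]
As $N\geq\ell T/(3L)$, this is exponentially small for $J\geq J_0$. Hence so is $\avg_e\mu_T(Z_e)$.

Let $\mathcal X_e$ be the set of $x\in\mathcal X$ for which \eqref{win} holds. By Step 3, $Z_e$ contains the $2^{-t_T-R_0T}$-neighborhood of $u_\alpha(-s_N)\mathcal X_e$. So $\mu_T(\mathcal X_e)\leq\mu_T(Z_e)+2^{-cT}$ by \eqref{nbhd}. By Step 2, $\mu_T(\mathcal X)\leq(16C_f/\eta)\avg_e\mu_T(\mathcal X_e)$.
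\end{proof}

\begin{proof}[Proof of Theorem \ref{IP}]
Enlarge $\mathcal F$ to make it $\Lambda$-invariant. There are countably many choices of data with $f\in\mathcal F$ and $J\geq J_0$. By Lemma \ref{predict} and a diagonal argument, there are shallow $x_T\in E_T$ which, for each such choice, are not exceptional for large $T$. Let $y_T$ be given. Moving it by at most $2^{-T^2}$ changes no $\bar f$, so we may assume that it is represented by a point of $M'$.

Let $p_*$ be a Lebesgue point of every $\bar f$, $f\in\mathcal F$. The elements $\lambda$ with $\overline{f\circ\lambda}(p_*)=\bar f(p_*)$ for all $f\in\mathcal F$ form a subgroup $\Lambda_*$. Suppose that $\Lambda_*\neq\Lambda$. Call a root $\alpha$ \textit{missing} if $u_\alpha(\Z[1/2])\not\subset\Lambda_*$. Some root $p_i-p_j$ is missing. By the commutator relations, for each $k\neq i,j$ one of $p_i-p_k$ and $p_k-p_j$ is missing too. So the missing roots contain a basis $\alpha_1,\dots,\alpha_r$.

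For each $i$ take $u_i\in u_{\alpha_i}(\Z[1/2])$ outside $\Lambda_*$. For some $f$, the bounded sequence $\overline{f\circ u_i^k}(p_*)$, $k\in\Z$, is not constant, and so it is not convex. Thus there are $f_i\in\mathcal F$ and a rational $\eta>0$ with $\overline{\Delta_{u_i}f_i}(p_*)>3\eta$ for all $i$. Fix an even $J$ larger than all the corresponding $J_0$. If $\mathcal B$ is a small enough rational cube containing $p_*$, then (i) holds for every $i$. By Theorem \ref{cross}, (ii) holds for some $i$. So $x_T$ is exceptional for large $T$, a contradiction.
\end{proof}

\section{Almost invariant measures}

We return to ordinary limits, and first draw two consequences of Theorem \ref{IP}.

\begin{lemma}\label{average}
Let $\mathcal D$ be a ball inside the unit ball of $\fa$, and let $\eta>0$. There is $c>0$ with the following property. Let $T\geq1/c$, let $\nu$ be a probability measure on $\Omega$ whose projection has density at most $2^{cT}$, and let $\bar\nu$ be the average of $a_q\nu$ over $q\in\fa_\Z\cap T\mathcal D$. Then $\df_{cT}(\varphi*\bar\nu)\leq\eta$.
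\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $c\to0$ and $T\to\infty$. Their defects are witnessed by one $s\in S$ and by functions $F=F_T$ that are bounded by $1$ and $2^{o(T)}$-Lipschitz on fibers. For $\chi\in C_c^\infty(G)$, the formula $f_\chi(x,y)=\int\chi(g)F(gy)\,dg$, with $F(*)=0$, defines a test sequence. Put $\chi_0=\varphi(s^{-1}\cdot)-\varphi$. The points $y$ with $\avg_qf_{\chi_0}(*,a_qy)\geq\eta/2$ have $\nu$-measure at least $\eta/4$. So their projection $E_T$ has Haar measure at least $2^{-o(T)}$.

Apply Theorem \ref{IP} to Haar measure on the section $*$, with $t_T=0$ and with $\chi$ in a countable $L^1$-dense set. Choose $y_T$ satisfying the inequality above. The functional $\chi\mapsto\int_{\mathcal D}\bar f_\chi$ is bounded on $L^1(G)$ and invariant under right translation by $\Lambda$, hence by $G$. So it is a multiple of $\int\chi$. But it is positive on $\chi_0$, whose integral is zero.
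\end{proof}

\begin{definition}
Functions $\Phi_T$ are \textit{negligible} for measures $\mu_T$ if for each $\varepsilon>0$ there is $c>0$ such that $\mu_T(\Phi_T>\varepsilon T)\leq2^{-cT}$ for all large $T$. Here $T$ may run through any infinite set of integers.
\end{definition}

\begin{lemma}\label{nodrift}
Let $b,c,K>0$ and $t=bT$. Let $\mu_T$ be probability measures on $\Omega$ with absolutely continuous projections, such that $\|g\mu_T-\mu_T\|_{2t}\leq2^{-cT}$ for $|g|\leq1$. Then $\max\{\dr^t(a_q,\cdot):q\in\fa_\Z,\ |q|\leq KT\}$ is negligible for $\mu_T$.
\end{lemma}

\begin{proof}
Property (T), applied to the square root of the density, shows that the projection of $\mu_T$ is exponentially close to Haar measure. Let $T'=\lfloor b'T\rfloor$ with $b'$ small. Writing $g$ as a product of elements of norm at most $1$, we see that Theorem \ref{IP} applies with $T'$ in place of $T$ and with $t_{T'}=t+CT'$.

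Call $q\in\fa_\Z$ \textit{short} if $|q|\leq T'/2$. Let $\Phi_j$ be the maximum of $\dr^t(a_q,\cdot)$ over sums $q$ of $j$ short vectors. Suppose that $\Phi_1$ is not negligible. Then for some $\varepsilon>0$, the set $E_T=\{\Phi_1>\varepsilon T\}$ has measure at least $2^{-o(T)}$ along a subsequence. Each $x\in E_T$ belongs to a pair $\omega=(x,y)$ with $h(\omega)\leq t+CT'$ and $|h(a_q\omega)-h(\omega)|>\varepsilon T$ for some short $q$.

The functions $f_\lambda=h\circ\lambda-h$, set to zero on the diagonal, are test sequences. They satisfy $f_{\lambda\lambda'}=f_\lambda\circ\lambda'+f_{\lambda'}$. By Theorem \ref{IP} we can choose the pairs $\omega$ so that $\lambda\mapsto\bar f_\lambda$ is a homomorphism. It vanishes, because $\Lambda$ is perfect. Along the ultrafilter, $h(a_{[T'p]}\omega)/T'$ converges uniformly to a Lipschitz function of $p$ on the unit ball. Its distributional derivative along $v\in\fa_\Z$ is $\bar f_{a_v}=0$. So it is constant, contrary to the choice of $\omega$. Thus $\Phi_1$ is negligible.

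By \eqref{sub}, $\Phi_{j+1}\leq\Phi_1+\max_q\Phi_j\circ a_q$, where $q$ runs over the polynomially many short vectors. If $\Phi_j$ is negligible, then so is this maximum, by \eqref{nbhd} and \eqref{near}. So every $\Phi_j$ is negligible, and a fixed $j$ covers all $|q|\leq KT$.
\end{proof}

Lemma \ref{average} gives a small defect, while Lemma \ref{nodrift} needs an exponentially small one. Property (T) closes the gap. We use the familiar passage from $L^1$ to $L^2$ by indicator functions (compare \cite{RS}).

\begin{lemma}\label{halve}
There is $C_3$ such that for every finite positive measure $\nu$ on $\Omega$ and every $t$, some positive measure $\nu'$ satisfies
\[
\|\nu'-\nu\|_{t-C_3}\leq C_3\df_t(\nu),\qquad\df_{t-C_3}(\nu')\leq\tfrac12\df_t(\nu).
\]
\end{lemma}

\begin{proof}
Suppose that $(\nu_i,t_i)$ is a counterexample for $C_3=i$, with defect $b_i>0$. Let $\mathcal A$ be the algebra of uniformly bounded sequences $(F_i)$ of Borel functions on $\Omega$ whose fiberwise Lipschitz constants are $o(2^{t_i})$. Its uniform closure is $C(Z)$ for a compact $\Lambda$-space $Z$. Taking limits along an ultrafilter, put
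\[
\sigma_\lambda(F)=\lim b_i^{-1}\int F_i\,d(\lambda\nu_i-\nu_i).
\]
This is a signed measure on $Z$ whose norm is at most the word length of $\lambda$, and $\sigma_{\lambda\lambda'}=\sigma_\lambda+\lambda\sigma_{\lambda'}$. Regard these measures as elements of $L^1(\zeta)$, for a quasi-invariant probability measure $\zeta$ dominating them all.

The formula
\[
\lambda(z,u)=\Big(\lambda z,\ \frac{d(\lambda\zeta)}{d\zeta}(\lambda z)\,u+\sigma_\lambda(\lambda z)\Big)
\]
defines a measure-preserving action on $Z\times\R$. It takes the subgraph of $\beta\in L^1(\zeta)$ to the subgraph of $\lambda\beta+\sigma_\lambda$. Let $Y$ be the subgraph of $0$. Then $1_{\lambda Y}-1_Y$ is a cocycle with values in $L^2$, and by property (T) it is a coboundary (the Delorme--Guichardet theorem \cite{BHV}). Let $\xi_k$ be the mean of $1_{\lambda Y}$ over $k$ steps of the lazy random walk on $\Lambda$. By the spectral theorem there is an invariant function $\xi\in1_Y+L^2$ with $\|\xi_k-\xi\|_2\to0$.

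Choose $\theta\in(1/3,2/3)$ with $\{\xi=\theta\}$ null. The set $\{1/4<\xi<3/4\}$ has finite measure. So the symmetric difference of $\{\xi_k>\theta\}$ and the invariant set $\{\xi>\theta\}$ has measure tending to zero. Now $\{\xi_k>\theta\}$ is the subgraph of a pointwise quantile of finitely many $\sigma_\lambda$. Hence there is a finite Borel partition of unity $(w_\lambda)$ such that $\beta=\sum w_\lambda\sigma_\lambda$ satisfies
\[
\|\sigma_s+s\beta-\beta\|<1/4\quad\text{for all } s\in S.
\]
Approximating in $L^1(\sum|\sigma_\lambda|)$ and applying a Lipschitz retraction onto the simplex, we may take the $w_\lambda=(w_{\lambda,i})$ to form a partition of unity in $\mathcal A$.

Put $\nu'_i=\sum_\lambda w_{\lambda,i}\cdot\lambda\nu_i$, a positive measure. As functionals on $\mathcal A$, $(\nu'_i-\nu_i)/b_i$ tends to $\beta$, and $(s\nu'_i-\nu'_i)/b_i$ tends to $\sigma_s+s\beta-\beta$. Any sequence of functions allowed in the norms $\|\cdot\|_{t_i-i}$ lies in the unit ball of $\mathcal A$. So $\nu'_i$ satisfies both inequalities with $C_3=i$ for some $i$, a contradiction.
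\end{proof}

Fix a smooth compactly supported probability density $\varphi'$ that is positive on $\{|g|\leq3\}$.

\begin{lemma}\label{improve}
There are $\eta_0,c>0$ such that the following holds for large $t$. If $\nu$ is a probability measure with $\df_{8t}(\nu)\leq\eta_0$, then there is a probability measure $\nu'$ with $\|\nu'-\nu\|_{4t}\leq1/4$ such that $\mu=\varphi'*\nu'$ satisfies $\|g\mu-\mu\|_{2t}\leq2^{-ct}$ for $|g|\leq1$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{halve} $\lfloor4t/C_3\rfloor$ times and normalize. For small $\eta_0$ this gives $\nu'$ with $\|\nu'-\nu\|_{4t}\leq1/4$ and $\df_{4t}(\nu')\leq2^{-ct}$.

Let $F$ be allowed in the norm $\|\cdot\|_{2t}$, and put $\Psi(g)=\int F(gx)\,d\nu'(x)$. Let $j$ be a small constant multiple of $t$. For $g$ in a fixed compact set and $\lambda$ of word length $O(j)$, we have $\Psi(g\lambda)=\Psi(g)+O(2^{-j})$. The function $\Psi_j(g)=\avg_{|g'|\leq2^{-j}}\Psi(g'g)$ satisfies the same estimate and is $C2^j$-Lipschitz. Every point of the compact set is within $2^{-2j}$ of such a $\lambda$. So $\Psi_j$ is constant there up to $O(2^{-j})$. If $\chi$ is a left translate of $\varphi'$ by an element of norm at most $1$, it follows that
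\[
\int\chi\Psi=\int\chi\Psi_j+O(2^{-j})=\Psi_j(1)+O(2^{-j}).
\]
This is the required estimate.
\end{proof}

For a smooth compactly supported probability density $\chi$ and $y\in M$, let $\nu_{\chi,y}$ be the image of $\chi(g)\,dg$ under $g\mapsto[g,y]$. Its projection to $G/\Gamma$ has bounded density.

\begin{theorem}\label{orbits}
Let $q,q'\in\fa_\Z$ be strictly dominant. For all small $b>0$, the function $x\mapsto\dr^{bT}(a_{T(q'-q)},a_{Tq}x)$ is negligible for $\nu_{\chi,y}$, uniformly in $y\in M$.
\end{theorem}

\begin{proof}
Let $\mathcal D$ be a small ball of dominant vectors $p$ for which $q-p$ and $q'-p$ are dominant. Let $8b$ be the constant given by Lemma \ref{average} for $\mathcal D$ and $\eta_0$, and put $t=bT$. It suffices to treat this $b$. If the theorem fails, then along a subsequence there are points $y=y_T$ and sets $E_T$, with $\nu_{\chi,y}(E_T)\geq2^{-o(T)}$, on which the drift exceeds $\varepsilon T$. Let $\nu$ be the normalized restriction of $\nu_{\chi,y}$ to $E_T$.

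Call $x$ \textit{bad} if $\dr^t(a_s,x)>\varepsilon T/2$ for some dominant $s\in\fa_\Z$ with $|s|\leq KT$, where $K=|q|+|q'|+1$. By \eqref{sub}, $a_px$ is bad for all $x\in E_T$ and $p\in\fa_\Z\cap T\mathcal D$. So $\bar\nu$ is carried by bad points.

Let $\Phi=\max_{|s|\leq KT}\dr^t(a_s,\cdot)$, with $s\in\fa_\Z$. Apply Lemma \ref{improve} to $\varphi*\bar\nu$, and then Lemma \ref{nodrift}. We find that $\Phi$ is negligible for $\varphi'*\nu'$. So for some $c>0$, all $x$ outside a set of $\nu'$-measure $o(1)$ satisfy
\[
\vol\{|g|\leq3:\Phi(gx)>\varepsilon T/10\}\leq2^{-cT}.
\]
By \eqref{nbhd} and \eqref{near}, the same holds with $\varepsilon T/4$ on a set of $(\varphi*\bar\nu)$-measure at least $1/2$. Call $x$ \textit{stable} if
\[
\vol\{|g|\leq2:\Phi(gx)>\varepsilon T/4\}\leq2^{-cT}.
\]
Then the stable points have $\bar\nu$-measure at least $1/2$. Hence for some dominant $p$,
\begin{equation}\label{both}
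\nu_{\chi,y}\{x:a_px\text{ is stable and bad}\}\geq2^{-o(T)}.
\end{equation}

Let $U$ be the upper unitriangular group. If $v$ is lower triangular with $|v|\leq1$ and $s$ is dominant, then $a_sva_{-s}$ is bounded. So $\Phi(vx)>\varepsilon T/4$ whenever $x$ is bad, by \eqref{sub}. The map $(v,u)\mapsto vu$ is a diffeomorphism onto an open subset of $G$. Therefore, if $x$ is stable, the $u\in U$ with $|u|\leq1$ and $ux$ bad have Haar measure at most $C2^{-cT}$. Consequently, for \textit{every} $x$, the $u\in U$ with $|u|\leq1/2$ for which $ux$ is stable and bad have measure at most $C2^{-cT}$.

For these $u$ the elements $a_{-p}ua_p$ are bounded. Substitute $a_{-p}ua_pg$ for $g$ in the integral that defines the left side of \eqref{both}, and average over $u$. This bounds it by $C2^{-cT}$, a contradiction.
\end{proof}

\section{Convergence of averages}

Let $\Omega_2=(G\times M\times M)/\Gamma$ be the space of pairs in a common fiber of $\Omega$. Distances and drifts in $\Omega_2$ are the maxima over the two coordinates. Define $\nu=\nu_{\chi,\mathbf y}$ on $\Omega_2$ for $\mathbf y\in M\times M$ as before. Call a function $F$ on $\Omega_2$ \textit{$t$-regular} if $|F|\leq1$, $|F(g\omega)-F(\omega)|\leq|g|$, and $F$ is $2^t$-Lipschitz on fibers.

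Since $n\geq3$, each negative simple root $\delta$ is a sum of roots $\alpha+\beta$ with $\beta$ positive. For each $\delta$ fix such a sum and a vector $p\in\fa_\Z$ with $\alpha(p)\leq0<\delta(p)$. Fix a strictly dominant $\varrho\in\fa_\Z$ such that all the vectors $\varrho-p$ are strictly dominant. The use of the Heisenberg group below is adapted from Lafforgue's proof of strong property (T) \cite{Laf}.

\begin{theorem}\label{converge}
There is a $G$-invariant probability measure $\mu=\mu_{\chi,\mathbf y}$ on $\Omega_2$ such that
\[
\Big|\int F\,d(a_{T\varrho}\nu)-\int F\,d\mu\Big|\leq C2^{-cT}
\]
for all $cT$-regular $F$. The constants $c,C>0$ do not depend on $\mathbf y$.
\end{theorem}

\begin{proof}
We show that $\int(F\circ u-F)\,d(a_{T\varrho}\nu)$ is exponentially small when $u=u_\delta(s)$, $|s|\leq1$, and $\pm\delta$ is a simple root. These elements generate $G$, so the estimate then holds for each fixed element of $G$. Taking this element to be $a_\varrho$ shows that the integrals converge at an exponential rate. The measures are tight, since their projections have bounded density, and the limit is $G$-invariant.

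If $\delta$ is positive, then $a_{-T\varrho}ua_{T\varrho}$ is exponentially close to the identity, and the estimate follows from the smoothness of $\chi$. So let $\delta=\alpha+\beta$ be negative, with $p$ as above. Put $q=\varrho-p$ and $\zeta=2^{-T\delta(p)}s$. Then $ua_{Tp}=a_{Tp}u_\delta(\zeta)$ and $|\zeta|\leq2^{-T}$.

Let $\theta$ be the convolution of $\varphi$ with the indicator function of the Dirichlet domain. It is Lipschitz, $\sum_\gamma\theta(g\gamma)=1$, and $\int_{|g|\geq R}\theta\leq C2^{-cR}$ by (F2). For bounded $\Phi$,
\[
\int\Phi\,d(a_{Tq}\nu)=\int_G\theta(g)\sum_\gamma\chi(a_{-Tq}g\gamma)\,\Phi[g,\gamma\mathbf y]\,dg,
\]
and the sum has boundedly many nonzero terms. Choose $b$ small, then $\varepsilon\leq b/C_0$ small, and require $c\leq b/4$. Cut $M\times M$ into at most $C2^{4mbT}$ sets $V_i$ of diameter at most $2^{-2bT}$, and pick $\mathbf z_i\in V_i$. With $\iota_R(g)=\min(1,\max(0,R-|g|))$, put
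\[
\xi_i(g)=\iota_{\varepsilon T+2}(g)F[a_{Tp}g,\mathbf z_i],\qquad
\eta_i(g)=\iota_{\varepsilon T}(g)\theta(g)\sum_{\gamma:\,\gamma\mathbf y\in V_i}\chi(a_{-Tq}g\gamma).
\]
For $|g|\leq\varepsilon T$ the sets $V_i$ have $d_g$-diameter at most $2^{-bT}$. By Theorem \ref{orbits}, $\dr^{bT}(a_{Tp},\cdot)\leq bT/2$ outside a set of exponentially small $a_{Tq}\nu$-measure. Where this holds, replacing $\gamma\mathbf y$ by $\mathbf z_i$ changes $F\circ a_{Tp}$ and $F\circ ua_{Tp}$ by at most $C2^{-bT/4}$. So up to an exponentially small error, our integral is
\begin{equation}\label{sum}
\sum_i\big\langle(u_\delta(-\zeta)-1)\xi_i,\eta_i\big\rangle
\end{equation}
in the left regular representation on $L^2(G)$.

Let $A_\alpha$ and $A_\beta$ be the averages of $u_\alpha(s')$ and $u_\beta(s')$ over $|s'|\leq\tau=2^{-T/4}$. The functions $\xi_i,\eta_i$ are bounded and supported in a ball of volume at most $2^{C\varepsilon T}$. Since $\alpha(p)\leq0$ and $\beta(q)>0$, we have $|A_\alpha\xi_i-\xi_i|\leq C\tau$ and $|A_\beta\eta_i-\eta_i|\leq C\tau$. Also,
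\[
\|A_\beta(u_\delta(-\zeta)-1)A_\alpha\|\leq C|\zeta|^{1/2}/\tau\leq C\tau.
\]
It is enough to check this in the irreducible representations of the Heisenberg group generated by $u_\alpha(\R)$ and $u_\beta(\R)$. Let the central element $u_\delta(\zeta)$ act by $e^{i\lambda\zeta}$, so that $\|u_\delta(-\zeta)-1\|\leq2|\lambda\zeta|^{1/2}$. If $\lambda\neq0$, use the Schr\"odinger model on $L^2(\R)$. There $A_\alpha$ is convolution with the uniform density on $[-\tau,\tau]$, and $A_\beta$ is multiplication by $\sin(\tau\lambda x)/(\tau\lambda x)$. Their product has Hilbert--Schmidt norm $C\tau^{-1}|\lambda|^{-1/2}$, which proves the bound.

Hence \eqref{sum} is at most $C2^{(4mb+C\varepsilon-1/4)T}$ in absolute value. This is exponentially small.
\end{proof}

To remove the dependence on $\chi$, we must reach the walls of the Weyl chamber.

\begin{lemma}\label{walls}
The measure $\mu_{\mathbf y}=\mu_{\chi,\mathbf y}$ does not depend on $\chi$, and $\mu_{\gamma\mathbf y}=\mu_{\mathbf y}$ for $\gamma\in\Gamma$.
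\end{lemma}

\begin{proof}
Let $w\in\fa_\Z$ be nonzero and dominant, and put $a=a_{KTw}$. We claim that $a\nu\to\mu$ as $T\to\infty$, if the integer $K$ is large.

Let $F$ be $0$-regular, and let $t=cT/2$ with $c$ from Theorem \ref{converge}. Put
\[
\Phi(\omega)=\sup_{\omega'}\big\{F(a_{-T\varrho}\omega')-2^{t/2}d(\omega,\omega')\big\},
\]
with $\omega'$ in the fiber of $\omega$. Then $F\circ a_{-T\varrho}\leq\Phi\leq1$. The function $\Phi$ is $2^{t/2}$-Lipschitz on fibers and $2^{RT}$-Lipschitz along $G$-orbits, with $R$ independent of $K$. By Lemma \ref{nodrift}, applied to the marginals of $\mu$, the drifts $\dr^t(a_{-T\varrho},\cdot)$ and $\dr^t(a,\cdot)$ are negligible for $\mu$. The first of these gives $\int\Phi\,d\mu=\int F\,d\mu+o(1)$. Let $\Phi_0$ be the conditional expectation of $\Phi$ on the $G$-invariant sets.

Let $U$ be generated by the root groups with $\alpha(w)>0$, and let $P$ be the opposite parabolic subgroup. Fix a small cube $V\subset U$ about the identity in exponential coordinates, and cut it into cubes $V_j$ of side comparable to $2^{-2RT}$. Outside a set of $\omega$ of $\mu$-measure $o(1)$, we have
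\begin{equation}\label{equi}
\avg_{u\in V_j}\Phi(gau\omega)=\Phi_0(\omega)+o(1)\quad\text{uniformly in $j$ and in } |g|\leq1.
\end{equation}
Indeed, smoothing $\Phi$ along $G$ at scale $2^{-2RT}$ changes it by $o(1)$ and makes its Sobolev norm $O(2^{2lRT})$. For large $K$, all but a proportion $2^{-c'KT}$ of the pairs $u,u'\in V_j$ satisfy $|au'u^{-1}a^{-1}|\geq c'KT$. So by (F4), the smoothed average differs from $\Phi_0$ by at most $2^{(CR-c''K)T}$ in $L^2(\mu)$. It suffices to let $g$ run over a $2^{-2RT}$-net, which leaves $2^{CRT}$ pairs $(j,g)$. Chebyshev's inequality gives \eqref{equi} when $K$ is large.

Call $\omega$ \textit{good} if \eqref{equi} holds and $\dr^t(a,u\omega)\leq t/4$ for all but a proportion $1/T$ of $u\in V$. The good points have $\mu$-measure $1-o(1)$. Put
\[
\Psi(\omega)=\avg_{u\in V}F(a_{-T\varrho}au\omega).
\]
Let $\omega$ be good, $d(\omega,\omega')\leq2^{-t}$ and $|g|\leq1/T$. Write $ug=vu'$ with $v\in P$ and $u'\in U$. The map $u\mapsto u'$ tends to the identity in $C^1$. Conjugation by $a$ does not expand $P$, so $g(u')=ava^{-1}$ is close to the identity and uniformly Lipschitz in $u'$. For all but a proportion $o(1)$ of $u'$,
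\[
F(a_{-T\varrho}aug\omega')\leq\Phi(g(u')au'\omega')\leq\Phi(g(u')au'\omega)+C2^{-t/4}.
\]
On each $V_j$ we may replace $g(u')$ by a constant, with error $C2^{-RT}$. So \eqref{equi} gives $\Psi(g\omega')\leq\Phi_0(\omega)+o(1)$. It follows that
\[
\Theta(\omega)=\sup_{g,\omega'}\big\{\Psi(g\omega')-2T|g|-2^{t+1}d(\omega,\omega')\big\}
\]
is at most $\Phi_0+o(1)$ at good points. Also $\Theta\geq\Psi$, and $\Theta/(CT)$ is $cT$-regular. The elements of $V$ move $a_{T\varrho}\nu$ by $o(1)$ in total variation. So by Theorem \ref{converge},
\[
\int F\,d(a\nu)=\int\Psi\,d(a_{T\varrho}\nu)+o(1)\leq\int\Theta\,d\mu+o(1)\leq\int F\,d\mu+o(1).
\]
Applying this to $-F$ as well proves the claim.

If $g$ commutes with $a_w$, the claim gives $\mu_{\chi(g^{-1}\cdot),\mathbf y}=g\mu_{\chi,\mathbf y}=\mu_{\chi,\mathbf y}$. As $w$ varies, these elements $g$ generate $G$, because $n\geq3$. So the functional $\chi\mapsto\lim\int\chi(g)F[a_{T\varrho}g,\mathbf y]\,dg$, which is bounded on $L^1(G)$, is left-invariant. It is therefore a multiple of $\int\chi$. This proves the first assertion. The second follows from $\nu_{\chi,\gamma\mathbf y}=\nu_{\chi(\cdot\,\gamma^{-1}),\mathbf y}$.
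\end{proof}

\section{Actions on Lipschitz manifolds}

We can now average the distance function.

\begin{proof}[Proof of Theorem \ref{factor}]
The distance between the two coordinates is a constant multiple of a $0$-regular function on $\Omega_2$. So by Theorem \ref{converge}, the pseudometrics
\[
D_T(y,y')=\int\chi(g)\,d_{a_{T\varrho}g}(y,y')\,dg
\]
converge to a pseudometric $D$ on $M$, with $|D-D_T|\leq C2^{-cT}$. By Lemma \ref{walls}, $D$ is $\Gamma$-invariant. Since $D_T\leq2^{CT}d$, a suitable choice of $T$ gives $D\leq Cd^{\,\vartheta}$ for some $\vartheta>0$. Let $\pi:M\to M_0$ be the quotient by the relation $D=0$. Then $M_0$ is a compact metric space of finite Hausdorff dimension, hence of finite topological dimension, and $\Gamma$ acts on it by isometries.

We show that for every $y\in M$, the closure of $\Gamma y$ contains a point $z$ with $\pi^{-1}(\pi(z))=\{z\}$. The first marginal of $\mu_{(y,y)}$ is a $G$-invariant measure carried by $(G\times\overline{\Gamma y})/\Gamma$. By Lemma \ref{nodrift} and the Borel--Cantelli lemma, $\dr^T(a_{T\varrho},x)=o(T)$ almost everywhere for it. By invariance and Fubini's theorem, there is $z\in\overline{\Gamma y}$ such that this holds at $x=[g,z]$ for almost every $g\in G$. If $z'\neq z$, then $d_{a_{T\varrho}g}(z,z')\geq2^{-o(T)}$ for almost every $g$. So $D_T(z,z')\geq2^{-o(T)}$, and therefore $D(z,z')>0$.

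Let $U$ be a neighborhood of the fiber through $y$. Choose $\varepsilon>0$ so that $U$ contains the $D$-ball of radius $2\varepsilon$ about $y$. Choose an open cell $V$ about $z$ inside the $D$-ball of radius $\varepsilon$. Since the fiber through $z$ is a point, $V$ contains a $D$-ball about $z$ of some radius $\varepsilon'\leq\varepsilon$. Choose $\gamma$ with $D(\gamma y,z)<\varepsilon'$. Then the open cell $\gamma^{-1}V$ contains the fiber through $y$ and lies in $U$.
\end{proof}

In particular $\pi$ is \textit{cell-like}: each fiber is contractible in each of its neighborhoods. We now quote three theorems. They are found in \cite{Dav1,Edw}, in \cite{OAI}, and in \cite{Mar} (see also \cite[section 7]{BFH1}), respectively.

\begin{theorem}[Daverman; Edwards]\label{DE}
If a finite-dimensional metric space $Y$ is the image of a $k$-manifold without boundary, $k\geq3$, under a proper cell-like map, then $Y\times\R^2$ is a $(k+2)$-manifold.
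\end{theorem}

\begin{theorem}[Hilbert--Smith conjecture; OpenAI]\label{HS}
If a second countable locally compact Hausdorff group has a faithful continuous action on a connected topological manifold without boundary, then it is a Lie group.
\end{theorem}

\begin{theorem}[Margulis]\label{SR}
If a lattice in $SL(n,\R)$, $n\geq3$, has a homomorphism with dense image into a connected compact Lie group, then the Lie algebra of that group is a sum of copies of $\mathfrak{su}(n)$.
\end{theorem}

The last two are used in the same way as in \cite{BDZ}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal K$ be the closure of the image of $\Gamma$ in the isometry group of $M_0$. It is a compact metrizable group. Theorem \ref{DE}, applied to $M\times\R^3\to M_0\times\R^3$, shows that $M_0\times\R^5$ is a connected manifold of dimension $m+5$. The group $\mathcal K$ acts faithfully on it, so $\mathcal K$ is a Lie group by Theorem \ref{HS}.

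Suppose that its identity component is nontrivial. Then this component has an orbit $O\subset M_0$ that is not a point. Since $O\times\R^5$ embeds in an $(m+5)$-manifold, $\dim O\leq m$. The orbit carries an invariant Riemannian metric, whose isometry group has dimension at most $m(m+1)/2<n^2-1$. But a finite-index subgroup of $\Gamma$ is dense in the identity component. By Theorem \ref{SR}, every nontrivial quotient of that component has dimension at least $n^2-1$. This is a contradiction, so $\mathcal K$ is finite.

Every $\Gamma$-orbit in $M_0$ is now closed. By the proof of Theorem \ref{factor}, it contains a point with a single preimage. So $\pi$ is injective, and the action on $M$ factors through $\mathcal K$.
\end{proof}

\section{Actions on the circle and on surfaces}

In dimensions one and two the last step needs only classical results. A quotient of the circle or of a closed surface by a map as in Theorem \ref{factor} is homeomorphic to the original manifold. For surfaces this is the theorem of Moore and of Roberts and Steenrod (see \cite{Dav2}). A compact group acting faithfully on such a manifold is a Lie group (see \cite{MZ}). So we obtain the following without Theorem \ref{HS}.

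\begin{theorem}
Bi-Lipschitz actions of a lattice in $SL(n,\R)$ have finite image on the circle if $n\geq3$, and on every compact surface if $n\geq4$.
\end{theorem}

Together with \cite{DKN}, the first case gives another proof of Theorem \ref{circle}.

In any dimension less than $n-1$, Theorem \ref{main} shows that a continuous action with infinite image cannot be made Lipschitz by a change of coordinates, or by any choice of Lipschitz structure on $M$. It does not exclude all continuous actions. Our argument needs a metric for which the action is Lipschitz and in which small balls have Euclidean covering and contraction properties. Whether Theorem \ref{main} holds for arbitrary homeomorphisms is not settled here.

\end{document}
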